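\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title[Pearson equation and lattice $\beta$ ensembles]
{Pearson equation and Tracy--Widom laws in lattice and $q$-lattice $\beta$ ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Log-gases on a linear lattice or a $q$-lattice are considered for general
$\beta>0$. Their extreme particles are shown to converge to the Airy$_\beta$
point process at every regular soft edge. For general $\beta$ this was known
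only for a particular gamma function interaction, and then only for
$\beta\ge1$. Our result includes the unmodified interaction $|x-y|^\beta$, for
which no loop equations are known, and it gives the edge limit of the
Jack--Plancherel measure for all values of the Jack parameter. The starting
point is a summation by parts, like that implied by the Pearson equation, applied to a
block of consecutive particles. This yields rigidity with logarithmic error,
for any number of bands and in the presence of saturated regions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The soft edge of continuous $\beta$ ensembles}
The Gaussian $\beta$ ensemble is the probability density function (PDF) on
$y_1>\cdots>y_n$ proportional to
\begin{equation}\label{1.1}
\prod_{l=1}^n e^{-\beta n y_l^2/4}\prod_{1\le j<k\le n}|y_k-y_j|^\beta .
\end{equation}
Its limiting density is the semicircle on $(-2,2)$. It is a theorem of
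Ram\'{\i}rez, Rider and Vir\'ag \cite{RRV} that for each $\beta>0$ and each
fixed $k$,
\begin{equation}\label{1.2}
\big(n^{2/3}(y_j-2)\big)_{j=1}^k\ \longrightarrow\
\big(\cA^{(\beta)}_j\big)_{j=1}^k
\end{equation}
in distribution. Here $-\cA_1^{(\beta)}<-\cA_2^{(\beta)}<\cdots$ are the
eigenvalues of the stochastic Airy operator. The points $\{\cA_j^{(\beta)}\}$
form the Airy$_\beta$ process, and the law of $\cA_1^{(\beta)}$ is the
Tracy--Widom $\beta$ distribution. The same limit is known for wide classes of
weights on the real line \cite{BEY,BFG,KRV}.

\subsection{Lattice $\beta$ ensembles and their soft edge}\label{S1.2}
The most direct discrete version of (\ref{1.1}) is the probability
proportional to
\begin{equation}\label{1.3}
\prod_{l=1}^N w(y_l)\prod_{1\le j<k\le N}|y_k-y_j|^\beta ,
\end{equation}
with each $y_l$ restricted to $\mathbb Z$, or to a $q$-lattice $\{q^n\}$ with
$q=e^{-\lambda/N}$. For $\beta=2$ this is a determinantal point process. On
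$\mathbb Z$ its edge behaviour is then well understood \cite{Jo00,BKMM}, while
moments and limiting densities on the $q$-lattice are studied in
\cite{FLSY,BJM}. For general $\beta$ the ensemble (\ref{1.3}) on $\mathbb Z$
was considered by Johansson \cite{Jo00} and F\'eral \cite{Fe08}, who obtained
laws of large numbers and large deviations. To our knowledge its edge
fluctuations have remained undetermined.

Progress for general $\beta$ has come from changing the model. Borodin, Gorin
and Guionnet \cite{BGG} set $\theta=\beta/2$, require the spacings to lie in
$\theta+\mathbb Z_{\ge0}$, and replace the factor $d^\beta$ for a pair at
distance $d$ by
\begin{equation}\label{1.4}
J_\theta(d)={\Gamma(d+1)\Gamma(d+\theta)\over\Gamma(d)\Gamma(d+1-\theta)} .
\end{equation}
This choice admits exact loop equations (Nekrasov's equations), from which
Gaussian global fluctuations follow. See \cite{BoGG} for the multi-band
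theory, and \cite{DK} for a $q$-analogue. Using the same equations, Guionnet
and Huang \cite{GH} proved rigidity for analytic weights. For $\beta\ge1$ they
also proved convergence to Airy$_\beta$ at an edge bordering an empty region.

One application in \cite{GH} is to the Jack--Plancherel measure on partitions
$\lambda$ of $n$,
\begin{equation}\label{1.5}
M_n^{(\theta)}(\lambda)={n!\,\theta^n\over h_\theta(\lambda)},\qquad
h_\theta(\lambda)=\prod_{\square\in\lambda}
\big(a(\square)+\theta l(\square)+\theta\big)
\big(a(\square)+\theta l(\square)+1\big),
\end{equation}
where $a(\square)$ and $l(\square)$ are the arm and leg lengths. The case
$\theta=1$ is the Plancherel measure, whose longest rows converge to Airy$_2$
\cite{BDJ,BOO,Jo01,Ok00}. The extension to general $\theta$ was posed as a
problem by Do\l\k{e}ga and F\'eray \cite{DF}, and was obtained in \cite{GH}
for $\theta\ge1/2$. The recent study \cite{Xu} of the associated Jack process
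calls on that result in the same range. We mention too the characterisations
of Airy$_\beta$ by pole dynamics \cite{HZ} and by loop equations \cite{BH}.

Thus the edge limit has been missing for (\ref{1.3}), for (\ref{1.4}) with
$\beta<1$, and for the $q$-deformations of both. Our aim is to obtain it in
all these cases by one argument.

\subsection{Rigidity via the Pearson equation}
A weight on $\mathbb Z$ has Pearson pair $(\sigma,\tau)$ if
$w(x+1)/w(x)=(\sigma(x)+\tau(x))/\sigma(x+1)$. When the boundary terms vanish,
this is equivalent to the summation by parts formula
\begin{equation}\label{1.6}
\sum_x\sigma(x)f(x)w(x)=\sum_x\big(\sigma(x)+\tau(x)\big)f(x+1)w(x).
\end{equation}
Ledoux \cite{Le05} used (\ref{1.6}) to derive equations for Laplace transforms
in the classical discrete ensembles. Forrester, Li, Shen and Yu \cite{FLSY}
carried the method to the $q$-lattice, where the shift is $x\mapsto qx$. As
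in \cite{FLSY}, we use the explicit change of the weight under
a lattice shift.

For general $\beta$, shifting one particle at a time incurs a second order
error of size one per particle. We instead shift a whole block of consecutive
particles. The singular part of the interaction within the block is then
unchanged, and the second order error is only $O(\log N)$. Hence the analogue
of (\ref{1.6}) bounds the Laplace transform of the total force on the block.
In Section \ref{S2} two such bounds are combined to show that a typical
configuration satisfies the equilibrium conditions up to $O(\log N)$.

Rigidity then follows from the maximum principle; see Theorem \ref{T1}. This
last step is modelled on discrepancy estimates from the theory of Fekete
points and zeros of polynomials \cite{Bl92,To93}, and maximum principles have
been used for the planar Coulomb gas in e.g.~\cite{Am21}. No regularity of the
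equilibrium density is needed. In particular the estimate extends to saturated
regions, as was anticipated in \cite{GH}.

\subsection{Comparison with the Gaussian ensemble}
In Section \ref{S3} we condition on all particles except those nearest the
edge, as is done in \cite{BEY,GH}. In those works different boundary
conditions are compared by an argument which requires $\beta\ge1$. We compare
them by stochastic monotonicity, which holds for all $\beta>0$. Monotone
couplings have previously been used in this way for the edge of lozenge
tilings \cite{AH}.

The main result is Theorem \ref{T2}. It says that at any edge where the
limiting density vanishes like a square root, the scaled extreme particles
converge to Airy$_\beta$. In Section \ref{S4} it is applied to (\ref{1.3}), to
(\ref{1.4}) and its $q$-analogue, to edges of saturated regions, and to
(\ref{1.5}). For the latter, and every $\theta>0$, we obtain
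\begin{equation}\label{1.7}
\Big(\theta^{-5/6}n^{-1/6}\big(\lambda_j-2\sqrt{\theta n}\big)\Big)_{j=1}^k
\ \longrightarrow\ \big(\cA_j^{(2\theta)}\big)_{j=1}^k .
\end{equation}

\section{Pearson equation for blocks of particles}\label{S2}

\subsection{The class of ensembles}
Fix $\beta>0$ and $\theta>0$, with no relation assumed between them. A
configuration is a tiling of $[0,L]$, $L=\theta N+M$, by $N$ \emph{rods} of
length $\theta$ and $M$ \emph{holes} of length $1$. The particles
$x_1<\cdots<x_N$ are the midpoints of the rods. Thus
$x_l\in\theta(l-\frac12)+\mathbb Z$ and $x_{l+1}-x_l\ge\theta$. For $\theta=1$
a configuration is an $N$-element subset of $\{\frac12,\dots,L-\frac12\}$.

We give a configuration probability proportional to
\begin{equation}\label{2.1}
\cW(x)=\prod_{l=1}^N e^{-v_L(x_l)}
\prod_{1\le j<k\le N}|y_k-y_j|^\beta\,e^{r_L(x_k-x_j)},\qquad y_l=X(x_l/L).
\end{equation}
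The linear lattice corresponds to $X(s)=s$, and the $q$-lattice to
$X(s)=-e^{-\lambda s}$. The following is assumed as $L\to\infty$.
\begin{itemize}
\item[(A1)] $N=mL+O(1)$ with $0<m<1/\theta$, and $X\in C^3[0,1]$ with $X'>0$.
\item[(A2)] $|r_L'(d)|\le C/d^2$ for $\theta\le d\le L$.
\item[(A3)] $v_L\in C^1[0,L]$, and both $\sup|v_L'|$ and the total variation of
$v_L'$ are $O(\log L)$. Also $v_L(x)=\beta LV(x/L)+O(\log L)$ uniformly, for a
continuous function $V$.
\end{itemize}

Constants may be added to $v_L$ and $r_L$ without changing the ensemble. We
take $r_L(L)=0$, so that $|r_L(d)|\le C/d$. Only the values of $v_L$ on
$[\theta/2,L-\theta/2]$ enter (\ref{2.1}), and in examples it is extended
linearly beyond this interval. The logarithm of the Pearson ratio is
$v_L(x)-v_L(x+1)$, so (A3) allows this ratio to have zeros and poles at the
ends of the lattice, as happens for the classical weights. Throughout, $C,c>0$
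and implied constants are independent of $L$ and of the configuration.

\subsection{Summation by parts}
Regard a configuration as a word in $N+M$ tiles. A \emph{move} $\pi$ takes the
tile in one specified position of the word and reinserts it at another. The
tiles in between are then all translated by $1$ or by $\theta$. There are
$O(L^2)$ moves, and each is a bijection of the set of configurations. Define
the Pearson ratio of a move by
\[
R_\pi(x)=\cW(\pi x)/\cW(x).
\]
Changing the summation variable gives, for any function $f$,
\begin{equation}\label{2.2}
\big\langle R_\pi(x)f(\pi x)\big\rangle=\big\langle f(x)\big\rangle .
\end{equation}
For $N=1$, and moves of adjacent tiles, these identities amount to
(\ref{1.6}). Now set $f=1$. By Markov's inequality and a union bound, for
fixed $D>0$ and large $L$,
\begin{equation}\label{2.3}
\PP\big(\log R_\pi\le(D+3)\log L\ \text{ for all }\pi\big)\ge1-L^{-D}.
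\end{equation}

To make use of (\ref{2.3}) we must estimate $R_\pi$. Let $P\subset[0,L]$ be
the union of the rods, and write
\[
\ell(x,x')=\log|X(x/L)-X(x'/L)|=\log|x-x'|-\log L+k(x/L,x'/L).
\]
By (A1) the function $k$ is $C^2$ on $[0,1]^2$. Introduce the energy and the
potential
\begin{align}
H(P)&={1\over\theta}\int_Pv_L(x)\,dx
-{\beta\over2\theta^2}\int_P\int_P\ell(x,x')\,dx\,dx',\label{2.4}\\
\phi(x)&=v_L(x)-{\beta\over\theta}\int_P\ell(x,x')\,dx'.\label{2.5}
\end{align}
We note from (A3), and a direct estimate of the integral, that
\begin{equation}\label{2.6}
\phi(x)-\phi(x')=O(\log L)\quad\text{whenever }x-x'=O(1).
\end{equation}

\begin{proposition}\label{P1}
For every configuration and every move,
\[
\log R_\pi=H(P)-H(\pi P)+O(\log L).
\]
\end{proposition}

\begin{proof}
We must show that $\log\cW+H$ changes by $O(\log L)$ under a move. There are
three contributions.

The value $v_L(x_l)$ differs from the mean of $v_L$ over the $l$-th rod by at
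most $\theta$ times the variation of $v_L'$ on that rod. By (A3) the sum of
these differences is $O(\log L)$ in every configuration.

The mean of $k(x/L,x'/L)$ over a pair of rods differs from its value at the
midpoints by $O(L^{-2})$. So $k$ contributes
$-{\beta\over2}\sum_lk(x_l/L,x_l/L)+O(1)$, and this changes by $O(1)$ under a
move.

Up to a constant, what remains is $\sum_{j<l}\hat r(x_l-x_j)$, where
\[
\hat r(d)=r_L(d)+\beta\log d-{\beta\over\theta^2}
\int_0^\theta\!\!\int_0^\theta\log(d+u-u')\,du\,du' .
\]
For $\theta\le d\le L$ we have $|\hat r(d)|\le C/d$ and
$|\hat r'(d)|\le C/d^2$. If the reinserted tile is a rod, the pairs containing
it contribute $O(\sum_{j\le N}1/j)$, both before and after the move. Among the
other pairs, a distance changes only if one rod is in the translated block and
the other is not. The total change from these pairs is
$O(\sum_{i,j\le N}(i+j)^{-2})$. Both bounds are $O(\log L)$.
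\end{proof}

\begin{proposition}\label{P2}
In any configuration, let $x$ be a point of a rod and $x^*$ a point of a hole.
There are moves $\pi_1,\pi_2$ such that
\begin{equation}\label{2.7}
\theta\log R_{\pi_1}+\log R_{\pi_2}=\phi(x)-\phi(x^*)+O(\log L).
\end{equation}
\end{proposition}

\begin{proof}
By reflection we may suppose that the rod is to the left of the hole. Let
$J=[x_-,x_+]$ run from the left end of the rod to the right end of the hole.
Let $\pi_1$ carry the hole to the left end of $J$. Its effect is to translate
$P\cap J$ by $1$. Let $\pi_2$ carry the rod to the right end of $J$. Its
effect is to translate $J\setminus P$ by $-\theta$.

To treat both together, write $\chi_P=\chi_{S_0}+\epsilon\chi_S$, where $\chi$
denotes an indicator function and
\[
(S_0,S,\epsilon,t_*)=(P\setminus J,\ P\cap J,\ 1,\ 1)\quad\text{or}\quad
(P\cup J,\ J\setminus P,\ -1,\ -\theta).
\]
For $t$ between $0$ and $t_*$ we have $S+t\subset J$. Let $H_t$ be the energy
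with $S$ replaced by $S+t$. The double integral of $\log|x-x'|$ over $S+t$
does not depend on $t$, so
\[
H_t={\rm const}+{\epsilon\over\theta}\int_S\psi(x+t)\,dx
-{\beta\over2\theta^2}\int_S\int_S
k\Big({x+t\over L},{x'+t\over L}\Big)\,dx\,dx',
\]
where $\psi$ is given by (\ref{2.5}) with $P$ replaced by $S_0$. Since
$\int_S\int_S\log|x+t-x'|\,dx\,dx'$ is even in $t$, its derivative vanishes at
$t=0$. It follows that
\begin{equation}\label{2.8}
H_0'={\epsilon\over\theta}\int_S\phi'(x)\,dx .
\end{equation}

In both cases $S_0$ contains all of $J$ or none of it. Hence in the interior
of $J$, as an inequality between measures,
\[
|d\psi'(x)|\le|dv_L'(x)|+C\Big({1\over x-x_-}+{1\over x_+-x}\Big)dx .
\]
For $u\in J$, the set of $x\in S$ such that $u$ lies between $x$ and $x+t$ has
measure at most $\min(|t|,u-x_-,x_+-u)$. Consequently
\[
\int_S|\psi'(x+t)-\psi'(x)|\,dx\le
\int_J\min(|t|,u-x_-,x_+-u)\,|d\psi'(u)|=O(\log L).
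\]
The term involving $k$ has second derivative $O(1)$ in $t$. So
$H_{t_*}-H_0=t_*H_0'+O(\log L)$. By (\ref{2.8}) and Proposition \ref{P1},
\[
\theta\log R_{\pi_1}=-\int_{P\cap J}\phi'(x)\,dx+O(\log L),\qquad
\log R_{\pi_2}=-\int_{J\setminus P}\phi'(x)\,dx+O(\log L).
\]
The sum of the right hand sides is $\phi(x_-)-\phi(x_+)+O(\log L)$, and
(\ref{2.7}) follows from (\ref{2.6}).
\end{proof}

\subsection{The equilibrium measure and rigidity}
The equilibrium density $\rho$ is the minimiser of
\[
\int_0^1V(s)\rho(s)\,ds
-{1\over2}\int_0^1\!\!\int_0^1\log|X(s)-X(t)|\,\rho(s)\rho(t)\,ds\,dt
\]
subject to $0\le\rho\le1/\theta$ and $\int_0^1\rho=m$. Let $\mu$ be the image
of $\rho(s)\,ds$ under $X$. With $\tilde V=V\circ X^{-1}$, set
\[
G(z)=\int{d\mu(y)\over z-y},\qquad
\Phi(y)=\tilde V(y)-\int\log|y-y'|\,d\mu(y').
\]
It is standard (see e.g.~\cite{DS}) that the minimiser exists and is unique.
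Moreover it is characterised by the property that, after a suitable constant
is added to $V$, almost everywhere
\begin{equation}\label{2.9}
\Phi(X(s))\ge0\ \text{ where }\rho(s)<1/\theta,\qquad
\Phi(X(s))\le0\ \text{ where }\rho(s)>0 .
\end{equation}
We fix this choice of constant.

\begin{theorem}\label{T1}
Assume {\rm(A1)--(A3)}. For each $D>0$ there is a $C$ such that, for large
$L$, the following hold with probability at least $1-L^{-D}$.
\begin{itemize}
\item[(i)] For all $z$ with $|{\rm Im}\,z|\ge1/L$,
\[
\bigg|\sum_{l=1}^N{1\over z-y_l}-LG(z)\bigg|\le{C\log L\over|{\rm Im}\,z|}.
\]
\item[(ii)] For all real $y$,
$\big|\#\{l:y_l\ge y\}-L\mu([y,\infty))\big|\le C\log^2L$.
\item[(iii)] We have $L\Phi(X(x/L))\le C\log L$ at each point $x$ of a rod,
and $L\Phi(X(x/L))\ge-C\log L$ at each point $x$ of a hole.
\end{itemize}
\end{theorem}

\begin{proof}
We work on the event (\ref{2.3}), and write $\varepsilon=(\log L)/L$. Define
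$\gamma$ by $\beta L\gamma=\max_P\phi$. According to Proposition \ref{P2},
\begin{equation}\label{2.10}
{\phi\over\beta L}\le\gamma+C\varepsilon\ \text{ on }P,\qquad
{\phi\over\beta L}\ge\gamma-C\varepsilon\ \text{ on }[0,L]\setminus P .
\end{equation}
The measure of $P$ is $\theta mL+O(1)$. Replace $P$, or else its complement,
by its $t$-neighbourhood in $[0,L]$, with $t=O(1)$ chosen so that the
resulting set $\tilde P$ has measure exactly $\theta mL$. By (\ref{2.6}), the
bounds (\ref{2.10}) hold for the same $\phi$ with $P$ replaced by $\tilde P$.

Let $\tilde\mu$ be the image under $X$ of
$\theta^{-1}\chi_{\tilde P}(Ls)\,ds$, and define
\[
u(z)=\int\log|z-y|\,d(\tilde\mu-\mu)(y).
\]
Both measures have bounded density and mass $m$. So $u$ is continuous on the
Riemann sphere, and $u(\infty)=0$. The sets $P$ and $\tilde P$ differ by
measure $O(1)$, so from (A3) and (\ref{2.5}),
\begin{equation}\label{2.11}
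{\phi(x)\over\beta L}=\Phi(y)-u(y)+O(\varepsilon),\qquad y=X(x/L).
\end{equation}

Let $\Sigma_+$ and $\Sigma_-$ be the supports of the positive and negative
parts of $\tilde\mu-\mu$. The positive part is carried by points of $\tilde P$
at which $\rho<1/\theta$. The negative part is carried by points outside
$\tilde P$ at which $\rho>0$. Thus (\ref{2.9})--(\ref{2.11}) give
\[
u\ge-\gamma-C\varepsilon\ \text{ on }\Sigma_+,\qquad
u\le-\gamma+C\varepsilon\ \text{ on }\Sigma_- .
\]
Now $u$ is superharmonic off $\Sigma_+$ and subharmonic off $\Sigma_-$,
including at infinity. By the maximum principle both inequalities hold
everywhere. Evaluating at infinity shows $\gamma=O(\varepsilon)$, and so
\begin{equation}\label{2.12}
\sup_{z\in\mathbb C}|u(z)|\le C\varepsilon .
\end{equation}
(If $\tilde\mu=\mu$ then $u=0$, and $\gamma=O(\varepsilon)$ follows by
evaluating (\ref{2.11}) at a boundary point of $\tilde P$ in $(0,L)$.)
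Statement (iii) is now read off from (\ref{2.10}) and (\ref{2.11}).

Next let $f(z)=\int\log(z-y)\,d(\tilde\mu-\mu)(y)$. This is analytic off
$X([0,1])$, it vanishes at infinity, and its real part is $u$. By (\ref{2.12})
and the gradient estimate for harmonic functions,
\begin{equation}\label{2.13}
|f'(z)|\le C\varepsilon/{\rm dist}\,(z,X([0,1])).
\end{equation}
For $|{\rm Im}\,z|\ge1/L$ the difference between $\sum_l(z-y_l)^{-1}$ and
$L\int(z-y)^{-1}d\tilde\mu(y)$ is at most
\[
{C\over L}\sum_{l=1}^N{1\over|z-y_l|^2}+{C\over|{\rm Im}\,z|}
\le{C'\over|{\rm Im}\,z|},
\]
since the $y_l$ are at least $c/L$ apart. Together with (\ref{2.13}) this
gives (i).

Finally, $f$ has mean zero on a large fixed circle, so by (\ref{2.13}) it is
$O(\varepsilon)$ there. Integrate $f'$ down a vertical line from this circle
to $y\in X([0,1])$. Above height $1/L$ use (\ref{2.13}). Below it use
$|f'(y+i\eta)|\le C\log(1/\eta)$, which holds because the densities are
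bounded. The result is $f(y+i0)=O(\varepsilon\log L)$. Since
${\rm Im}\,f(y+i0)=\pi(\tilde\mu-\mu)([y,\infty))$, this gives (ii).
\end{proof}

\begin{remark}
Let $g$ be a fixed $C^2$ function, extended to the plane with compact support.
Then $\int g\,d(\tilde\mu-\mu)={1\over2\pi}\int_{\mathbb C}u\,\Delta g$. So on
the same event, (\ref{2.12}) gives $\sum_lg(y_l)-L\int g\,d\mu=O(\log L)$.
\end{remark}

\section{The soft edge limit}\label{S3}

\subsection{Regular edges}
Let $0<s_0<1$ and $b=X(s_0)$. We call $b$ a \emph{regular right edge} if the
following holds.
\begin{itemize}
\item[(E)] The measure $\mu$ has no mass in some interval to the immediate
right of $b$. For some $\kappa>0$ and real $G_b$,
\begin{equation}\label{3.1}
G(z)=G_b-\kappa^{3/2}\sqrt{z-b}+O(|z-b|),\qquad z\to b,\quad{\rm Im}\,z>0 .
\end{equation}
For $s$ in a fixed neighbourhood of $s_0$, the functions $V(s)$ and $v_L(Ls)$
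are $C^2$, and $|v_L''(Ls)|\le C/L$.
\end{itemize}
Left edges reduce to right edges by reflection. No condition is placed on
$\mu$ away from $b$, so there may be other bands on either side.

By (\ref{3.1}), just to the left of $b$ the density of $\mu$ is
\begin{equation}\label{3.2}
\pi^{-1}\kappa^{3/2}\sqrt{b-y}+O(b-y).
\end{equation}
Thus $\Phi=0$ there, by (\ref{2.9}). Since
$\Phi'(y)=\tilde V'(y)-{\rm Re}\,G(y+i0)$ almost everywhere, it follows that
for some $r_0>0$
\begin{equation}\label{3.3}
\tilde V'(b)=G_b,\qquad \Phi(y)\ge c(y-b)^{3/2}\quad(b\le y\le b+2r_0).
\end{equation}
Introduce the edge variable
\[
a=\kappa L^{2/3}(y-b).
\]
Let $a_1>a_2>\cdots$ be its values at the particles with $y<b+r_0$, the
sequence being continued by $-\infty$. Let $F_L(t_1,\dots,t_K)$ be the joint
distribution function of the left hand side of (\ref{1.2}) with
$n=\lfloor L\rfloor$ and $k=K$.

\begin{theorem}\label{T2}
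Let $\beta,\theta>0$, and assume {\rm(A1)--(A3)} and {\rm(E)}. Set
$K=\lfloor L^{1/10}\rfloor$ and $\delta_L=L^{-1/100}$. For large $L$, and all
$t_1,\dots,t_K\in(-\infty,\infty]$,
\begin{multline}\label{3.4}
F_L(t_1-\delta_L,\dots,t_K-\delta_L)-\delta_L\le
\PP(a_1\le t_1,\dots,a_K\le t_K)\\
\le F_L(t_1+\delta_L,\dots,t_K+\delta_L)+\delta_L .
\end{multline}
In particular, for fixed $k$, $(a_j)_{j=1}^k$ converges in distribution to
$(\cA_j^{(\beta)})_{j=1}^k$.
\end{theorem}

The proof occupies the rest of this section. We use the notation
\[
\alpha_j=-(3\pi j/2)^{2/3},\quad\Lambda=|\alpha_K|,\quad
I=[-\tfrac65\Lambda,\Lambda],\quad\omega=K^{1/6},\quad\delta=K^{-1/8}.
\]
Note that $\alpha_{2K}=-2^{2/3}\Lambda$ is at a distance of order $\Lambda$
from $I$, and that $\omega/\Lambda$ is of order $L^{-1/20}$.

\subsection{The force due to the distant particles}
The \emph{environment} $\cE$ consists of the number of particles with
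$y<b+r_0$, and the positions of all particles other than $a_1,\dots,a_K$. Call
a particle \emph{distant} if it is not one of $a_1,\dots,a_{2K}$. With $x$ the
lattice coordinate corresponding to $a$, define a function of the environment
by
\begin{equation}\label{3.5}
\beta W(a)=v_L(x)-\sum_{l\ {\rm distant}}
\Big(\beta\log|X(x/L)-y_l|+r_L(|x-x_l|)\Big).
\end{equation}
The same definitions apply to the Gaussian ensemble (\ref{1.1}) with
$n=\lfloor L\rfloor$. There $a=n^{2/3}(y-2)$, the term $v_L$ is replaced by
$\beta ny^2/4$, and $r_L=0$.

We will see that $-W'$ is close to a function which does not depend on the
ensemble, namely
\begin{equation}\label{3.6}
g(z)=-\sqrt z-{1\over\pi}\int_{\alpha_{2K}}^0{\sqrt{|t|}\over z-t}\,dt
={1\over\pi}\int_{-\infty}^{\alpha_{2K}}\sqrt{|t|}
\Big({1\over z-t}+{1\over t}\Big)dt-{2\over\pi}\sqrt{|\alpha_{2K}|}.
\end{equation}
The second form shows that $g$ is real and decreasing on $I$, and that
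$g=O(\Lambda^{1/2})$ and $g'=O(\Lambda^{-1/2})$ near $I$.

For a suitably large constant $C$, call the environment \emph{good} if
\begin{itemize}
\item[(G1)] $|a_j-\alpha_j|\le C\omega K^{-1/3}$ for $K<j\le2K$;
\item[(G2)] no distant particle lies in $I$, and
$|W'(a)+g(a)|\le C\omega/\Lambda$ on $I$;
\item[(G3)] $\PP(a_1\ge\Lambda/2-1\mid\cE)\le1/L$.
\end{itemize}

\begin{proposition}\label{P3}
In both the lattice ensemble and the Gaussian ensemble, the environment is
good with probability $1-O(1/L)$.
\end{proposition}

\begin{proof}
Consider the lattice ensemble, and let $\hat\mu$ be the measure $L\mu$ written
in the variable $a$. By Theorem \ref{T1} and (\ref{3.3}), with probability at
least $1-L^{-2}$,
\begin{equation}\label{3.7}
\begin{gathered}
\text{the number of particles in each half-line is its $\hat\mu$-measure}
+O(\omega),\\
\text{and }a_1\le\omega .
\end{gathered}
\end{equation}
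Markov's inequality then gives (G3) with probability at least $1-1/L$. We now
show that (\ref{3.7}) implies (G1) and (G2).

By (\ref{3.2}), the density of $\hat\mu$ on $[-2\Lambda,0]$ is
\begin{equation}\label{3.8}
\pi^{-1}\sqrt{|t|}+O(\Lambda L^{-1/3}).
\end{equation}
Since $\Lambda^2L^{-1/3}=O(1)$, we have
$\#\{j:a_j\ge t\}={2\over3\pi}|t|^{3/2}+O(\omega)$ on this interval. This
gives the estimate in (G1) for $K<j\le2K+1$.

It follows that the counting measure of the distant particles, minus the
restriction of $\hat\mu$ to the complement of $[\alpha_{2K},0]$, is supported
at distance at least $c\Lambda$ from $I$. Its distribution function is
$O(\omega)$. Write $a^{(l)}$ for the edge coordinate of $y_l$. Integration by
parts gives, for $a\in I$,
\begin{equation}\label{3.9}
\sum_{l\ {\rm distant}}{1\over a-a^{(l)}}
=\int_{\mathbb R\setminus[\alpha_{2K},0]}{d\hat\mu(t)\over a-t}
+O(\omega/\Lambda).
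\end{equation}
Replacing $a$ by $z=a+iL^{-2}$ changes both this integral and $g$ by $O(1/L)$.
By (\ref{3.1}),
\[
\int_{\mathbb R}{d\hat\mu(t)\over z-t}
=\kappa^{-1}L^{1/3}G_b-\sqrt z+O(\Lambda L^{-1/3}).
\]
We subtract the integral over $[\alpha_{2K},0]$, using (\ref{3.8}), with error
$O(\Lambda L^{-1/3}\log L)$. On comparing with (\ref{3.6}), we see that
(\ref{3.9}) equals
\begin{equation}\label{3.10}
\kappa^{-1}L^{1/3}G_b+g(a)+O(\omega/\Lambda).
\end{equation}

Next, near $s_0$ the function $v_L(Ls)/(\beta L)-V(s)$ is $O((\log L)/L)$ and
has bounded second derivative. Its first derivative is therefore
$O(\sqrt{(\log L)/L})$. Using $\tilde V'(b)=G_b$, this gives
\begin{equation}\label{3.11}
{1\over\beta}{d\over da}v_L(x)=\kappa^{-1}L^{1/3}G_b
+O\big(\Lambda L^{-1/3}+L^{-1/6}\sqrt{\log L}\big).
\end{equation}
Finally, in lattice units the distant particles are at least $\theta$ apart,
and are at distance at least $c\Lambda L^{1/3}$ from $x$. Since
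$dx/da=O(L^{1/3})$, (A2) shows that the terms $r_L$ contribute $O(1/\Lambda)$
to $W'$. Subtracting (\ref{3.10}) from (\ref{3.11}) now gives (G2).

For the Gaussian ensemble we use \cite[Th.~2.4]{BEY}. This states that for all
$\beta,\xi>0$ there is a $c>0$ such that, for large $n$ and each $j$, the
probability that $y_j$ is further than $n^{-2/3+\xi}\min(j,n+1-j)^{-1/3}$ from
the corresponding quantile of the semicircle is at most $e^{-n^c}$. For small
$\xi$ this implies (\ref{3.7}). The semicircle satisfies (\ref{3.1}) with
$b=2$ and $\kappa=G_b=1$, and $\tilde V(y)=y^2/4$ has $\tilde V'(2)=1$. So the
above working applies with $L$ replaced by $n$.
\end{proof}

\subsection{Removal of the lattice}
For a good environment, let $Q_\cE$ be the probability measure with PDF
proportional to
\begin{equation}\label{3.12}
\prod_{i=1}^K\bigg(e^{-\beta W(a_i)}\prod_{j=i+1}^{2K}(a_i-a_j)^\beta\bigg),
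\qquad \Lambda/2>a_1>\cdots>a_K>a_{K+1}.
\end{equation}
In the Gaussian ensemble this is exactly the law of $(a_1,\dots,a_K)$ given
$\cE$ and $a_1<\Lambda/2$. In the lattice ensemble it is an approximation.

\begin{proposition}\label{P4}
In either ensemble, let $\cE$ be good. The conditional law of
$(a_1,\dots,a_K)$ given $\cE$ can be coupled with $Q_\cE$ so that, with
probability $1-O(L^{-1/10})$, all coordinates differ by $O(KL^{-1/3})$.
\end{proposition}

\begin{proof}
The Gaussian case follows from (G3). In the lattice case, let $\xi_j$ be the
lattice coordinate of $a_j$, and write $a_j=a(\xi_j)$. For $|a|\le2\Lambda$ we
have
\[
{da\over d\xi}=\kappa X'(s_0)L^{-1/3}\big(1+O(\Lambda L^{-2/3})\big).
\]
Hence, up to a constant and a factor $\exp O(K^2\Lambda L^{-2/3})$, the PDF
(\ref{3.12}) in the variables $\xi_1,\dots,\xi_K$ is
\[
f(\xi)=\prod_{i=1}^K\bigg(e^{-\beta W(a(\xi_i))}
\prod_{j=i+1}^{2K}(\xi_i-\xi_j)^\beta\bigg).
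\]
To the same accuracy the conditional lattice weight is $f^{\rm lat}(\xi)$,
obtained from $f$ by replacing each $d^\beta$ by $d^\beta e^{r_L(d)}$. Since
$K^2\Lambda L^{-2/3}=O(L^{-2/5})$, we may work with $f$ and $f^{\rm lat}$.

Because $|r_L(d)|\le C/d$, there is a constant $C_0\ge\theta$ such that
\begin{equation}\label{3.13}
\max(d-C_0,0)^\beta\le d^\beta e^{r_L(d)}\le(d+C_0)^\beta,\qquad
\theta\le d\le L .
\end{equation}
Define $e\in\mathbb R^K$ by $e_i=(C_0+1)(K+1-i)$, and let $u\in[0,1)^K$.
Adding $e+u$, or $e-u$, to $(\xi_1,\dots,\xi_K)$ increases every difference
$\xi_i-\xi_j$ occurring in $f$ by at least $C_0$. It moves each $a_i$ by
$O(KL^{-1/3})$. By (G2) we have $W'=O(K^{1/3})$, so the change in
$\beta\sum_iW(a_i)$ is at most
\[
\eta=CK^{7/3}L^{-1/3}=O(L^{-1/10}).
\]

Let $Z(t)$ be the sum of $f^{\rm lat}$ over lattice configurations with
$a_1<t$. Let $Z_c$ be the integral of $f$ over the region in (\ref{3.12}).
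Each $\xi_i$ ranges over a fixed coset of $\mathbb Z$. So each point $\zeta$
of that region can be written uniquely as $\zeta=\xi-e+u$, with $\xi$ in the
product of these cosets and $u\in[0,1)^K$. The spacings of $\xi$ are at least
$C_0\ge\theta$, so $\xi$ is a lattice configuration, and it has
$a_1<\Lambda/2+1$. The first inequality in (\ref{3.13}) gives
$f(\zeta)\le e^\eta f^{\rm lat}(\xi)$. Integrating, and using (G3),
\begin{equation}\label{3.14}
Z_c\le e^\eta Z(\Lambda/2+1)\le e^\eta(1-1/L)^{-1}Z(\Lambda/2-1).
\end{equation}

Now draw $\xi$ from the lattice law conditioned on $a_1<\Lambda/2-1$, and draw
$u$ uniformly and independently. The point $\zeta=\xi+e+u$ lies in the region
of (\ref{3.12}), and its PDF is $f^{\rm lat}(\xi)/Z(\Lambda/2-1)$. The second
inequality in (\ref{3.13}) gives $f^{\rm lat}(\xi)\le e^\eta f(\zeta)$. By
(\ref{3.14}) the PDF of $\zeta$ is therefore at most
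$e^{2\eta}(1-1/L)^{-1}f(\zeta)/Z_c$. Two PDFs related by such a bound are at
total variation distance $O(\eta+1/L)$. By (G3), removing the conditioning on
$a_1$ costs a further probability $1/L$.
\end{proof}

\subsection{Monotonicity}
We require the following form of Holley's inequality \cite{Ho74,Pr74,KR80}.
Suppose that two PDFs on $\mathbb R^K$ satisfy
\begin{equation}\label{3.15}
f_1(u)f_2(v)\le f_1(u\wedge v)f_2(u\vee v)\qquad\text{for all }u,v,
\end{equation}
where $\wedge$ and $\vee$ denote the coordinatewise minimum and maximum. Then
$f_2$ stochastically dominates $f_1$. In particular, each set
$B_t=\prod_{j=1}^K(-\infty,t_j]$ has at least as much mass under $f_1$ as
under $f_2$. Below, $t+\delta$ means that $\delta$ is added to every
coordinate.

\begin{proposition}\label{P5}
Let $\cE$ and $\bar\cE$ be good environments, each from either ensemble. For
large $L$ and all $t$,
\[
Q_{\bar\cE}(B_{t-\delta})\le Q_\cE(B_t).
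\]
\end{proposition}

\begin{proof}
Quantities belonging to $\bar\cE$ carry a bar. Let $f_1$ be the PDF of
$Q_\cE$, and let $f_2$ be the PDF of $Q_{\bar\cE}$ translated by $\delta$ in
each coordinate. Up to normalisation,
\[
f_p(a_1,\dots,a_K)=\prod_{i=1}^Kw_p(a_i)
\prod_{1\le i<j\le K}\max(a_i-a_j,0)^\beta,\qquad p=1,2 .
\]
Here $w_1$ is supported on $(a_{K+1},\Lambda/2)$, and $w_2$ on
$(\bar a_{K+1}+\delta,\Lambda/2+\delta)$. Each pair factor is a log-concave
function of $a_i-a_j$, and so satisfies (\ref{3.15}) on its own. It thus
suffices to show that $w_1(u)w_2(v)\le w_1(v)w_2(u)$ for real $u>v$.

Since $\omega K^{-1/3}=K^{-1/6}=o(\delta)$, (G1) gives
\begin{equation}\label{3.16}
\bar a_j+\delta-a_j\ge\delta/2,\qquad K<j\le2K .
\end{equation}
So both endpoints of the support of $w_2$ lie to the right of those of $w_1$.
If $u>v$ and $w_1(u)w_2(v)\ne0$, then $u$ and $v$ lie in the intersection of
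the supports. It remains to check that $w_2/w_1$ is increasing there. We have
\[
{1\over\beta}{d\over da}\log{w_2(a)\over w_1(a)}
=\sum_{j=K+1}^{2K}{\bar a_j+\delta-a_j\over(a-a_j)(a-\delta-\bar a_j)}
+W'(a)-\bar W'(a-\delta).
\]
The denominators are positive and at most $C\Lambda^2$. So by (\ref{3.16}) the
sum is at least $cK\delta/\Lambda^2$, which is of order $K^{-11/24}$. By (G2),
and because $g$ is decreasing, the last two terms together are at least
$-2C\omega/\Lambda$, which is of order $K^{-1/2}$. The total is therefore
positive for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\cE$ be a good environment for one of the two ensembles, and $\bar\cE$ a
good environment for the other. Since $KL^{-1/3}=o(\delta)$, Propositions
\ref{P4} and \ref{P5} give
\begin{align*}
\PP(B_t\mid\bar\cE)&\le Q_{\bar\cE}(B_{t+\delta})+CL^{-1/10}\\
&\le Q_\cE(B_{t+2\delta})+CL^{-1/10}
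\le\PP(B_{t+3\delta}\mid\cE)+2CL^{-1/10}.
\end{align*}
Now average over both environments, using Proposition \ref{P3}. Since $\delta$
is of order $L^{-1/80}$, the two choices of ordering of the ensembles give the
two inequalities in (\ref{3.4}). The final statement then follows from
(\ref{1.2}).
\end{proof}

\begin{remark}\label{R1}
Theorems \ref{T1} and \ref{T2} remain true if (\ref{2.1}) is multiplied by
$e^{E(x)}$, where $E=O(\log L)$, and $E$ changes by $O(1/L)$ when a particle
with $x_l/L$ near $s_0$ takes a unit step. In Proposition \ref{P1} this factor
is absorbed by the error term. In Proposition \ref{P4} any two of the relevant
configurations are joined by $O(K\Lambda L^{1/3})$ unit steps, so $E$ is
constant up to $O(K\Lambda L^{-2/3})$. The form of the weight is used nowhere
else.
\end{remark}

\section{Applications}\label{S4}

\subsection{The interaction $|x-y|^\beta$ on a linear lattice or $q$-lattice}
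The ensemble (\ref{1.3}) on $L$ consecutive sites is the case $\theta=1$,
$r_L=0$ of (\ref{2.1}). Theorem \ref{T2} therefore applies at each regular
edge, for any weight satisfying (A3). This includes $e^{-\beta LV(x/L)}$ with
$V\in C^2[0,1]$. It also includes fixed powers of the binomial weight, and of
the little $q$-Laguerre weight $q^{n(\alpha+1)}(q^{n+1};q)_\infty$ of
\cite{FLSY} with $q=e^{-\lambda/L}$ and $\alpha/L$ fixed. Indeed for these
weights $|v_L''(x)|\le C/(1+x)+C/(1+L-x)$. An ensemble on an infinite lattice
is covered by conditioning, provided that with probability tending to one its
particles lie in a given range of $O(N)$ sites.

If the weight is $w^{\beta/2}$, then $V$ and $\mu$ do not depend on $\beta$.
Condition (E) can then be read off from the case $\beta=2$. We give one
example.

\begin{coro}
Let $\beta>0$, and let $N=mL+O(1)$ with $0<m<1/2$. Let the integers
$L-1\ge n_1>\cdots>n_N\ge0$ have probability proportional to
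\[
\prod_{l=1}^N\binom{L-1}{n_l}^{\beta/2}\prod_{1\le j<k\le N}|n_k-n_j|^\beta .
\]
Set $b=\frac12+\sqrt{m(1-m)}$ and $\kappa=2(m(1-m))^{1/6}(1-2m)^{-2/3}$. Then
$(\kappa L^{-1/3}(n_j-bL))_{j=1}^k$ converges in distribution to
$(\cA_j^{(\beta)})_{j=1}^k$.
\end{coro}

\begin{proof}
By Stirling's formula (A3) holds with $2V(s)=s\log s+(1-s)\log(1-s)$. Thus
$\mu$ is the equilibrium measure of the Krawtchouk ensemble. From
\cite[\S2.1]{BGG}, after a change of scale,
\[
ze^{-G(z)}=\tfrac12-m+\sqrt{(z-\tfrac12)^2-m(1-m)}.
\]
Expanding about $z=b$ gives (\ref{3.1}) with the stated $\kappa$.
\end{proof}

\subsection{The gamma function interaction}
Let $\beta=2\theta$ and $X(s)=s$. By the asymptotics of the digamma function,
$\log J_\theta(d)-2\theta\log d$ has derivative $O(d^{-2})$ for $d\ge\theta$.
Hence the interaction (\ref{1.4}) satisfies (A2), and Theorems \ref{T1} and
\ref{T2} apply to it for all $\beta>0$.

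The same holds with $X(s)=-e^{-\lambda s}$ when each $\Gamma$ in (\ref{1.4})
is replaced by $\Gamma_q$, $q=e^{-\lambda/L}$, and a factor $q^{-\theta d}$ is
included. Indeed $(\log\Gamma_q)'''(d)=O(d^{-2})$ for $c\le d\le CL$, and
$\Gamma_q(d+1)/\Gamma_q(d)=(1-q^d)/(1-q)$. So by Taylor's theorem the
interaction is a constant times
$(q^{-d/2}-q^{d/2})^{2\theta}e^{r_L(d)}$, with $r_L$ as in (A2). This is of
the form (\ref{2.1}) after a linear term is added to $v_L$.

For later use we recall the relation of (\ref{1.4}) to partitions. A
configuration corresponds to a partition $\lambda$ with at most $N$ rows and
$M$ columns by
\[
x_{N+1-j}=\lambda_j+\theta(N-j+\tfrac12).
\]
For the box in row $i$ and column $j$ set $c(\square)=j-1-\theta(i-1)$. Up to
a factor independent of $\lambda$, one has the standard identity (see
e.g.~\cite[\S2]{GS})
\begin{equation}\label{4.1}
{1\over h_\theta(\lambda)}\prod_{\square\in\lambda}(\theta N+c(\square))\
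\propto\ \prod_{l=1}^N{1\over\Gamma(x_l-\frac\theta2+1)}
\prod_{1\le j<k\le N}J_\theta(x_k-x_j).
\end{equation}
Also, multiplying along rows shows
\begin{equation}\label{4.2}
\prod_{\square\in\lambda}(\theta N+c(\square))\propto
\prod_{l=1}^N\Gamma(x_l+\tfrac\theta2),\qquad
\prod_{\square\in\lambda}(M-c(\square))\propto
\prod_{l=1}^N{1\over\Gamma(L-\frac\theta2-x_l+1)} .
\end{equation}

\subsection{Edges of saturated regions}
At the boundary of a region where $\rho=1/\theta$, it is the holes which are
sparse. After all lengths are divided by $\theta$, the holes become rods of
length $1/\theta$ and the rods become holes of length $1$. We call this the
dual configuration.

\begin{coro}
Assume {\rm(A1)} and {\rm(A3)}. Suppose that either {\rm(a)} $\theta=1$ and
$r_L=0$, or {\rm(b)} the interaction is {\rm(\ref{1.4})}. Then the dual
ensemble has equilibrium density $\theta(1-\theta\rho)$. At each of its
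regular edges, the extreme holes scaled as in Theorem \ref{T2} converge to
Airy$_\beta$ in case {\rm(a)}, and to Airy$_{4/\beta}$ in case {\rm(b)}.
\end{coro}

\begin{proof}
In case (a), express the product over pairs of particles in terms of the
product over all pairs of sites. This shows that the holes have weight
(\ref{2.1}) with $r_L=0$ and
\[
v_L^*(x)=-v_L(x)+\beta\log\Big(\Gamma(x+\tfrac12)\Gamma(L-x+\tfrac12)\Big)
+\beta\sum_{x'}k\Big({x\over L},{x'\over L}\Big)
-\beta k\Big({x\over L},{x\over L}\Big),
\]
where the sum is over all sites. This satisfies (A3) with
$V^*(s)=-V(s)+\int_0^1\log|X(s)-X(t)|\,dt$. For the density $1-\rho$ we have
$\Phi^*=-\Phi$, so (\ref{2.9}) holds. Now apply Theorem \ref{T2}.

In case (b), let
$w_0(x)=1/(\Gamma(x-\frac\theta2+1)\Gamma(L-\frac\theta2-x+1))$. By
(\ref{4.1}) and (\ref{4.2}), the ensemble with weight $w_0$ gives $\lambda$
probability proportional to
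\[
{1\over h_\theta(\lambda)}\prod_{\square\in\lambda}
(\theta N+c(\square))(M-c(\square)).
\]
This is unchanged by transposing $\lambda$, replacing $\theta$ by $1/\theta$,
and interchanging $N$ and $M$. The weight $w_0$ is symmetric under reflection.
So the dual of this ensemble is the ensemble of the same form with parameter
$1/\theta$, whose weight we denote by $w_0^*$.

A general weight contributes the extra factor $\exp(-\sum_lf(x_l))$, where
$f=v_L+\log w_0$. Let $x_j^*$ be the midpoints of the holes. The midpoint rule
gives
\[
\theta\sum_{l=1}^Nf(x_l)+\sum_{j=1}^Mf(x_j^*)=\int_0^Lf(x)\,dx-\theta E .
\]
Here $|E|$ is at most a constant times the total variation of $f'$. Also $E$
changes by $O(1/L)$ when two adjacent tiles are interchanged in a region where
$f''=O(1/L)$. So the dual ensemble is of the type allowed in Remark \ref{R1},
with
\[
L^*=L/\theta,\qquad\beta^*=2/\theta=4/\beta,\qquad
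v^*_{L^*}(x)=-\theta^{-1}f(\theta x)-\log w_0^*(x).
\]
By Stirling's formula (A3) holds with
$V^*(s)=-\theta^2V(s)+\theta\int_0^1\log|s-t|\,dt$. For the density
$\theta(1-\theta\rho)$ we have $\Phi^*=-\theta^2\Phi$, so (\ref{2.9}) again
holds and Theorem \ref{T2} applies.
\end{proof}

\subsection{The Jack--Plancherel measure}

\begin{coro}
Let $\theta>0$, and let $\lambda$ have the law {\rm(\ref{1.5})}. For each
fixed $k$ the convergence {\rm(\ref{1.7})} holds in distribution as
$n\to\infty$.
\end{coro}

\begin{proof}
First let $n$ be Poisson with mean $T^2/\theta$, so that $\lambda$ has
probability $e^{-T^2/\theta}T^{2|\lambda|}/h_\theta(\lambda)$. Deleting the
first row, or the first column, leaves the arms and legs of the other boxes
unchanged. Hence
\[
\PP(\lambda_1=p)\le\prod_{a=0}^{p-1}{T^2\over(a+\theta)(a+1)},\qquad
\PP(\lambda_1'=p)\le\prod_{l=0}^{p-1}{T^2\over(\theta l+\theta)(\theta l+1)} .
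\]
Take $N=\lfloor4T/\theta\rfloor$ and $M=\lfloor4T\rfloor$, so that
$L=8T+O(1)$. Since $e<4$, with probability tending to one $\lambda$ has at
most $N$ rows and $M$ columns. We condition on this event.

By (\ref{4.1}) and (\ref{4.2}), the conditioned law has the interaction
(\ref{1.4}), and
\[
v_L(x)=\log\Gamma(x-\tfrac\theta2+1)+\log\Gamma(x+\tfrac\theta2)-2x\log T .
\]
Choose $X(s)=8s-4$. Then (A1)--(A3) hold with $m=1/(2\theta)$ and
$8\theta\tilde V'(y)=\log(y+4)$. Let $8\theta\mu$ have density $1$ on
$[-4,-2]$, density $\pi^{-1}\arccos(y/2)$ on $[-2,2]$, and density $0$
elsewhere. Comparing jumps across the real axis shows
\[
8\theta G(z)=\log(z+4)-\log{z+\sqrt{z^2-4}\over2}.
\]
Thus $\Phi'$ vanishes on $[-2,2]$ and is positive for $2<|y|<4$. This verifies
(\ref{2.9}), so $\mu$ is the equilibrium measure. Moreover (E) holds with
$b=2$ and $\kappa^{3/2}=1/(8\theta)$.

For fixed $j$, the $j$-th largest particle is at $y=\lambda_j/T+O(1/T)$.
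Theorem \ref{T2} therefore gives
\begin{equation}\label{4.3}
\big(\theta^{-2/3}T^{-1/3}(\lambda_j-2T)\big)_{j=1}^k\ \longrightarrow\
\big(\cA_j^{(2\theta)}\big)_{j=1}^k .
\end{equation}

It remains to fix $n$. The measures $M_n^{(\theta)}$ are the marginals of a
Markov chain which adds one box at each step \cite{Ke00}. Set
$T_\pm=\sqrt{\theta n}\pm n^{1/12}$, and stop the chain at independent Poisson
times with means $T_\pm^2/\theta$. With probability tending to one these times
lie on either side of $n$. Each row at time $n$ then lies between its values
at the two Poisson times. Since $n^{1/12}=o(n^{1/6})$, applying (\ref{4.3})
with $T=T_\pm$ gives (\ref{1.7}).
\end{proof}

\begin{remark}
The exponents in (\ref{3.4}) have not been optimised. Also, the $O(\log L)$
error in Proposition \ref{P2} is too large to identify the limiting law of
smooth linear statistics. Whether the central limit theorem of \cite{BGG}
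holds for (\ref{1.3}) with general $\beta$ is not decided by our working.
\end{remark}

\end{document}
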